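\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hm}{\mathcal H^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\GSBV}{\mathrm{GSBV}}
\newcommand{\GSBD}{\mathrm{GSBD}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\title[$GSBV^p$ and $GSBD^p$ functions are piecewise Sobolev]
{Functions in $GSBV^p$ and $GSBD^p$ are piecewise restrictions of Sobolev functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

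\begin{document}

\begin{abstract}
We prove a Sobolev approximation theorem for functions with jumps that needs neither a small jump set nor an exceptional set. To every set $J\subset\R^n$ of finite $\Hm$-measure we associate a partition of $\R^n$ with total perimeter at most $C(n)\Hm(J)$. On each piece, every function in $\GSBV^p$ or $\GSBD^p$, $1<p<\infty$, that jumps only in $J$ agrees with a Sobolev function defined on all of $\R^n$. The sum of the energies of these Sobolev functions is bounded by a constant times the bulk energy of the given function. The main tool is a multiscale cutting procedure whose cost is controlled by counting components along lines. As an application we obtain an anisotropic decomposition theorem for cross sections of any dimension $n\ge2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the analysis of free discontinuity problems rests on comparing a function with jumps to a Sobolev function. The starting point is the Poincar\'e inequality of De Giorgi, Carriero and Leaci \cite{DCL} for $\SBV$ functions with a small jump set. A counterpart for the symmetrized gradient is due to Chambolle, Conti and Francfort \cite{CCF}.

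A stronger statement is that a small jump set can be removed. After the planar result \cite{CFI}, Cagnetti, Chambolle and Scardia \cite[Theorem 1.2]{CCS} showed the following. If $\Omega\subset\R^n$ is a bounded Lipschitz domain, $1<p<\infty$ and $u\in\GSBD^p(\Omega)$, then there are $\omega\subset\Omega$ and $w\in W^{1,p}(\Omega;\R^n)$ with
\begin{equation}\label{eq:CCS}
u=w\text{ in }\Omega\setminus\omega,\qquad \Hm(\partial^*\omega)\le C\Hm(J_u),\qquad \int_\Omega|e(w)|^p\,dx\le C\int_\Omega|e(u)|^p\,dx,
\end{equation}
where $C=C(p,\Omega)$. Ginster and Gladbach \cite{GG} used a ball construction to prove an anisotropic version in $\GSBV^p$ for two-dimensional cross sections. These results say nothing about $u$ inside $\omega$. For a large jump set they allow $\omega=\Omega$.

For large jump sets Friedrich \cite{Fr} proved piecewise inequalities. He obtains a Poincar\'e inequality on a Caccioppoli partition in every dimension. In the plane he also obtains a Korn inequality, which for $u\in\GSBD^2$ controls the gradient in $L^r$, $r<2$. Such inequalities do not remove the jumps. For example, a disc with a slit supports both Poincar\'e's and Korn's inequality, but a function that jumps across the slit does not extend to a Sobolev function on the disc.

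In this paper we show that all jumps can be removed, piece by piece, however large the jump set is.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $J\subset\R^n$ be a Borel set with $\Hm(J)<\infty$. There are a finite or countable partition $(P_j)_{j\ge0}$ of $\R^n$ and cubes $T_j\supset P_j$, $j\ge1$, depending only on $J$, with
\begin{equation}\label{eq:per}
\sum_{j\ge0}\Per(P_j)+\sum_{j\ge1}\Per(T_j)\le C(n)\Hm(J),
\end{equation}
such that the following holds for all $p\in(1,\infty)$.
\begin{itemize}
\item[(i)] If $u\in\GSBV^p(\R^n)$ and $\Hm(J_u\setminus J)=0$, there are $w_j\in W^{1,p}_\loc(\R^n)$ with $u=w_j$ a.e.\ in $P_j$ and
\[
\sum_j\int_{\R^n}|\nabla w_j|^p\,dx\le C(n,p)\int_{\R^n}|\nabla u|^p\,dx .
\]
\item[(ii)] If $u\in\GSBD^p(\R^n)$ and $\Hm(J_u\setminus J)=0$, there are $w_j\in W^{1,p}_\loc(\R^n;\R^n)$ and rigid motions $a_j$ with $u=w_j$ a.e.\ in $P_j$ and
\[
\sum_j\int_{\R^n}|\nabla (w_j-a_j)|^p\,dx\le C(n,p)\int_{\R^n}|e(u)|^p\,dx .
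\]
\end{itemize}
For $j\ge1$, outside $3T_j$ the function $w_j$ is constant in case (i) and equal to $a_j$ in case (ii). Statement (i) also holds for $p=\infty$, with the estimate $\sup_j\|\nabla w_j\|_\infty\le C(n)\|\nabla u\|_\infty$.
\end{theorem}

Each $w_j$ is integrated over the whole space, not only over $P_j$. Hence the theory of Sobolev functions on $\R^n$ applies on every piece, with uniform constants and summable bounds. This includes the Sobolev and Morrey embeddings and Lipschitz truncation. Restricting the integrals in (ii) to $P_j$ gives a piecewise Korn inequality as a by-product.

On a bounded domain we obtain the following completion of \eqref{eq:CCS}.

\begin{theorem}\label{thm:domain}
Let $\Omega\subset\R^n$, $n\ge2$, be open, bounded and connected with Lipschitz boundary, and let $p\in(1,\infty)$. For every $u\in\GSBV^p(\Omega)$ there are a partition $(P_j)_{j\ge0}$ of $\Omega$ and $w_j\in W^{1,p}(\Omega)$ with $u=w_j$ a.e.\ in $P_j$ and
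\[
\sum_j\Per(P_j;\Omega)\le C\Hm(J_u),\qquad \sum_j\int_\Omega|\nabla w_j|^p\,dx\le C\int_\Omega|\nabla u|^p\,dx,
\]
where $C=C(p,\Omega)$. The same holds for $u\in\GSBD^p(\Omega)$, with $e(w_j)$ and $e(u)$ in place of $\nabla w_j$ and $\nabla u$.
\end{theorem}

Conversely, a scalar function of this form with both sums finite lies in $\GSBV^p(\Omega)$, by the $\SBV$ closure theorem applied to truncations. So Theorem \ref{thm:domain} characterizes $\GSBV^p(\Omega)$.

Next we consider the anisotropic setting of \cite{GG}. On $\R^m\times\R^n$ we write $\nabla'$ and $\nu'$ for the last $n$ components of the gradient and of the normal to the jump set.

\begin{theorem}\label{thm:aniso}
Let $I\subset\R^m$ be open, let $S\subset\R^n$ be a domain as in Theorem \ref{thm:domain}, and let $p\in(1,\infty)$. For every $u\in\GSBV^p(I\times S)$ there are a measurable partition $(P_j)_{j\ge0}$ of $I\times S$ and measurable functions $w_j$ such that $w_j(t,\cdot)\in W^{1,p}(S)$ for a.e.\ $t$, $u=w_j$ a.e.\ in $P_j$, and
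\begin{align*}
\sum_j\int_{I\times S}|\nabla'w_j|^p\,dx&\le C(p,S)\int_{I\times S}|\nabla'u|^p\,dx,\\
|(I\times S)\setminus P_0|+\int_I\sum_j\Per((P_j)_t;S)\,dt&\le C(p,S)\int_{J_u}|\nu'|\,d\mathcal H^{m+n-1}.
\end{align*}
Here $(P_j)_t=\{x':(t,x')\in P_j\}$.
\end{theorem}

The estimates of \cite[Theorem 1]{GG} correspond to $m=1$, $n=2$ and the single pair $(P_0,w_0)$. That result includes $p=1$, which we do not treat.

The case $p=\infty$ of Theorem \ref{thm:main} has a purely geometric consequence.

\begin{cor}\label{cor:geo}
Let $J\subset\R^n$ be closed with $\Hm(J)<\infty$, and let $d$ be the geodesic distance in $\R^n\setminus J$. After removing a null set, the partition of Theorem \ref{thm:main} satisfies $d(x,y)\le C(n)|x-y|$ whenever $x$ and $y$ lie in the same piece.
\end{cor}

It is tempting to prove Theorem \ref{thm:main} by applying \eqref{eq:CCS} on the maximal cubes in which $J$ is small. This fails already for a flat crack, since these cubes then have infinite total perimeter. Decompositions with controlled boundary into Lipschitz or John domains are known for simply connected planar domains \cite{Jo90,FrJohn}, and in higher dimensions under flatness assumptions \cite{Kr}. For general $J$ no such decomposition with uniform constants exists, as a cube with many tiny holes shows.

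Our construction proceeds from large to small scales. Whenever a component of the cracked body is almost disconnected inside a cube, we complete the disconnection by a small cut and start new pieces nearby. Each cut increases the number of components met by a definite proportion of the lines through the cube. On the other hand, a line can only change component where it crosses the crack. This bounds the total size of all cubes in which we cut. We then extend $u$ from each piece by a Whitney construction. The extension from $P_j$ may use values of $u$ outside $P_j$, and we do not claim that $P_j$ is an extension domain.

Several ingredients are borrowed. The use of integral geometry to bound the number of bad scales is inspired by Cheeger, Kleiner and Naor \cite{CKN} and Naor and Young \cite{NY}. The stopping time argument follows the corona constructions of David and Semmes \cite{DS}, and repeated removal of sparse cuts is familiar from graph clustering \cite{KVV}. The local estimates build on the coarea argument of \cite{DCL} and the simplex argument of \cite{CCF}. The extension is in the spirit of Jones \cite{Jo81}.

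After fixing notation, we construct the partition in Section \ref{sec:geo}. Theorem \ref{thm:main} is proved in Section \ref{sec:ext}, and the remaining statements are derived in Section \ref{sec:appl}.

\subsection{Notation}

Unless indicated otherwise, $C$ and $c$ are positive constants that depend only on $n$ in Section \ref{sec:geo}, and only on $n$ and $p$ in Section \ref{sec:ext}. We write $|A|$ for the Lebesgue measure and $\partial^*A$ for the essential boundary of $A$. Partitions and inclusions of sets of positive measure are understood up to null sets. Two such sets \emph{meet} if their intersection has positive measure. A \emph{rigid motion} is an affine map with skew-symmetric gradient.

We refer to \cite{AFP,DM} for the spaces $\GSBV$ and $\GSBD$. A function lies in $\GSBV^p(\R^n)$ if it is real-valued, lies in $\GSBV$ on every ball, and satisfies $\nabla u\in L^p(\R^n)$ and $\Hm(J_u)<\infty$. The space $\GSBD^p(\R^n)$ of vector fields is defined in the same way, using the approximate symmetrized gradient $e(u)$.

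A dyadic cube $Q$ of level $k\in\Z$ is half-open with side length $\ell(Q)=\ell_k=2^{-k}$. Its parent is $\widehat Q$, and $\lambda Q$ is the open concentric cube of side $\lambda\ell(Q)$. The cube of level $k$ containing $x$ is $Q_k(x)$. If $\ell(Q')=\ell(Q)/2$, then
\begin{equation}\label{eq:cubes}
Q'\subset Q\ \Rightarrow\ 5Q'\subset 3Q,\qquad\qquad Q'\subset 3Q\ \Rightarrow\ 5Q'\subset5Q\ \text{ and }\ 7Q'\subset7Q .
\end{equation}
Throughout we fix
\[
\beta=\tfrac1{16}\min\{1,|B_1|\},\qquad \delta=2^{-n-3}\beta .
\]

Let $\sigma$ be the normalized surface measure on $S^{n-1}$. On the lines $L=y+\R\theta$, $y\in\theta^\perp$, we use the measure $dL=d\Hm(y)\,d\sigma(\theta)$. Since projections are $1$-Lipschitz, every Borel set $\Gamma$ satisfies
\begin{equation}\label{eq:crofton}
\int\#(\Gamma\cap L)\,dL\le\Hm(\Gamma),
\end{equation}
see \cite[2.10.11]{Fed}. Sets defined by requiring that a segment avoid $\Gamma$ are coanalytic and therefore measurable.

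Finally, we use a standard consequence of compactness. If $\pi$ is a polynomial of degree at most two, $U$ is a cube, and $E\subset U$ satisfies $|E|\ge\gamma|U|$, then
\begin{equation}\label{eq:poly}
\sup_U|\pi|\le C(n,\gamma)\sup_E|\pi| .
\end{equation}

\section{Geometric result: Construction of the partition}\label{sec:geo}

\subsection{Components and trap cubes}

Let $\Gamma$ be a Borel set with $\Hm(\Gamma)<\infty$ and let $U$ be open. Denote by $\mathfrak A(U,\Gamma)$ the family of measurable sets $A\subset U$ with $\Hm(U\cap\partial^*A\setminus\Gamma)=0$. By Federer's criterion \cite[4.5.11]{Fed}, these sets have finite perimeter in $U$.

\begin{lemma}\label{lem:comp}
The family $\mathfrak A(U,\Gamma)$ is a $\sigma$-algebra on $U$, and pairwise disjoint members have total perimeter in $U$ at most $2\Hm(\Gamma)$. If $U$ is a cube, then $U$ is partitioned by the atoms of $\mathfrak A(U,\Gamma)$ modulo null sets. We call them \emph{components} and denote their collection by $\cC(U,\Gamma)$. Moreover:
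\begin{itemize}
\item[(i)] If $U'\subset U$ and $\Gamma'\supset\Gamma$, each member of $\cC(U',\Gamma')$ lies in a member of $\cC(U,\Gamma)$.
\item[(ii)] For a.e.\ line $L$, each interval of $L\cap U\setminus\Gamma$ lies in one member of $\cC(U,\Gamma)$, up to a set of zero length.
\end{itemize}
\end{lemma}

\begin{proof}
The family is closed under complements and finite unions. A set $A$ belongs to it if and only if $|D\chi_A|\le\Hm|_\Gamma$ in $U$. By lower semicontinuity this condition passes to limits in $L^1_\loc(U)$, so we have a $\sigma$-algebra. The perimeter bound holds because a set of finite perimeter has density $1/2$ at $\Hm$-a.e.\ point of its essential boundary.

If $U$ is a cube, the family is compact in $L^1(U)$. A non-atomic part would contain a Rademacher sequence, which has no convergent subsequence. Hence the atoms partition $U$.

For (i), note that $A\in\mathfrak A(U,\Gamma)$ implies $A\cap U'\in\mathfrak A(U',\Gamma')$. For (ii), use \eqref{eq:crofton} and the fact that on a.e.\ line a set of finite perimeter has a representative whose endpoints lie in its essential boundary \cite[Theorem 3.108]{AFP}.
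\end{proof}

We call a point $x$ \emph{$r$-free for $\Gamma$} if it sees a quarter of $B_r(x)$, that is,
\[
|\{y\in B_r(x):[x,y]\cap\Gamma=\emptyset\}|\ge\tfrac14|B_r| .
\]
A dyadic cube $Q$ is a \emph{$\Gamma$-trap} if the points of $3Q$ that are not $\ell(Q)$-free for $\Gamma$ have measure at least $\delta|Q|$. If $\Gamma\subset\Gamma'$, every $\Gamma$-trap is a $\Gamma'$-trap.

\begin{lemma}\label{lem:trap}
Almost every point is $r$-free for $\Gamma$ for all small $r$, and
\[
\sum_{Q\text{ a $\Gamma$-trap}}\ell(Q)^{n-1}\le C\Hm(\Gamma).
\]
\end{lemma}

\begin{proof}
Let $\tau(x,\theta)\in[0,\infty]$ be the length of the interval of $(x+\R\theta)\setminus\Gamma$ that contains $x$. Along a.e.\ line, the integral of $1/\tau$ is the number of bounded intervals. Hence \eqref{eq:crofton} gives
\[
\int_{\R^n}\int_{S^{n-1}}\frac{1}{\tau(x,\theta)}\,d\sigma\,dx\le\Hm(\Gamma).
\]
If $\tau(x,\theta)>2r$, then one of the segments $[x,x\pm r\theta]$ avoids $\Gamma$. So if $x$ is not $r$-free, then $\sigma(\{\tau(x,\cdot)\le2r\})\ge1/2$. This proves the first claim.

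For the second claim we use $\sum_{k:\,2\ell_k\ge\tau}\ell_k^{-1}\le4/\tau$ and obtain
\[
\sum_{Q\text{ a $\Gamma$-trap}}\ell(Q)^{n-1}\le\frac{3^n}\delta\sum_k\frac{|\{x\text{ not $\ell_k$-free}\}|}{\ell_k}\le\frac{8\cdot3^n}{\delta}\int_{\R^n}\int_{S^{n-1}}\frac1\tau\,d\sigma\,dx .\qedhere
\]
\end{proof}

\subsection{The cutting procedure}

Let $\widetilde J$ be the union of $J$ and the boundaries of all $J$-traps. By Lemma \ref{lem:trap}, $\Hm(\widetilde J)\le C\Hm(J)$. This enlargement is needed only for part (ii) of Theorem \ref{thm:main}.

By the relative isoperimetric inequality there is $c_0=c_0(n)>0$ such that, for $A\subset7Q$,
\begin{equation}\label{eq:iso}
\min\{|A|,|7Q\setminus A|\}\ge\delta|Q|\quad\Rightarrow\quad\Hm(7Q\cap\partial^*A)\ge2c_0\ell(Q)^{n-1}.
\end{equation}
Choose $k_0$ with $\Hm(\widetilde J)<c_0\ell_{k_0}^{n-1}$. Let $\eps\in(0,c_0]$, to be fixed in Lemma \ref{lem:cut}.

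We define increasing sets $\Gamma_k$, starting from $\Gamma_k=\widetilde J$ for $k\le k_0$. A cube $Q$ of level $k$ is a \emph{cut cube} if there are $K\in\cC(7\widehat Q,\Gamma_{k-1})$ and a measurable set $A\subset7Q$ with
\begin{equation}\label{eq:cut}
\begin{gathered}
\Hm(7Q\cap\partial^*A\setminus\Gamma_{k-1})\le\eps\ell_k^{n-1},\\
|K\cap5Q\cap A|\ge\delta|Q|,\qquad|K\cap5Q\setminus A|\ge\delta|Q| .
\end{gathered}
\end{equation}
In that case \eqref{eq:iso} gives $\Hm(\Gamma_{k-1}\cap7Q)\ge c_0\ell_k^{n-1}$. So there are no cut cubes of level $k\le k_0$, and inductively only finitely many of each level. For each cut cube we choose one such set $A=A_Q$ and put
\[
\Gamma_k=\Gamma_{k-1}\cup\bigcup_{Q\text{ cut, of level }k}(7Q\cap\partial^*A_Q),\qquad\Gamma_\infty=\bigcup_k\Gamma_k .
\]
The next lemma is the central estimate of the paper.

\begin{lemma}\label{lem:cut}
If $\eps=\eps(n)$ is small enough, then
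\[
\Hm(\Gamma_\infty)+\sum_{Q\text{ cut}}\ell(Q)^{n-1}\le C\Hm(J).
\]
\end{lemma}

\begin{proof}
For an open cube $U$ let $N(U,\Gamma,L)$ be the number of members of $\cC(U,\Gamma)$ that intersect $L$ in positive length. Define
\[
v(U,\Gamma)=\int(N(U,\Gamma,L)-1)_+\,dL .
\]
Lemma \ref{lem:comp}(ii) and \eqref{eq:crofton} give $v(U,\Gamma)\le\Hm(\Gamma\cap U)$.

Fix $M>k_0$ and put $h=\ell_M$. Choose a lattice $X=x_0+h\Z^n$ such that all coordinate hyperplanes through points of $X$ intersect $\Gamma_M$ in $\Hm$-null sets. Let $U_k(x)$ be the open cube with center $x$ and side $6\ell_k$. For $k\le M$ put
\[
V_k=\Big(\frac h{6\ell_k}\Big)^n\sum_{x\in X}v(U_k(x),\Gamma_k).
\]
Each point lies in at most $(6\ell_k/h)^n$ of these cubes, so $0\le V_k\le\Hm(\Gamma_M)$.

The cube $U_{k-2}(y)$ splits into the $4^n$ subcubes $U_k(y+z)$ with $z\in\{\pm3\ell_k,\pm9\ell_k\}^n\subset h\Z^n$. Therefore
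\begin{gather*}
V_k-V_{k-2}=\Big(\frac h{24\ell_k}\Big)^n\sum_{y\in X}\Delta(y),\\
\text{where}\quad\Delta(y)=\sum_zv(U_k(y+z),\Gamma_k)-v(U_{k-2}(y),\Gamma_{k-2}).
\end{gather*}

We first show that $\Delta(y)\ge0$. Let $N_z(L)$ be the number of members of $\cC(U_{k-2}(y),\Gamma_{k-2})$ that intersect $L\cap U_k(y+z)$ in positive length. By the choice of $X$, a.e.\ line passes from one subcube to the next at a point outside $\Gamma_M$. By Lemma \ref{lem:comp}(ii), the component at this point is counted in both subcubes. Together with Lemma \ref{lem:comp}(i) this yields
\begin{equation}\label{eq:count}
(N(U_{k-2}(y),\Gamma_{k-2},L)-1)_+\le\sum_z(N_z(L)-1)_+\le\sum_z(N(U_k(y+z),\Gamma_k,L)-1)_+ .
\end{equation}
Integration over $L$ gives $\Delta(y)\ge0$.

Now suppose that $x=y+3\ell_k(1,\dots,1)$ lies in a cut cube $Q$ of level $k$, with $K$ and $A=A_Q$ as in \eqref{eq:cut}. Then
\[
5Q\subset U_k(x)\subset7Q,\qquad 7\widehat Q\subset U_{k-2}(y).
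\]
Put $E=K\cap5Q\cap A$ and $F=K\cap5Q\setminus A$. By Lemma \ref{lem:comp}(i), both sets lie in the same member of $\cC(U_{k-2}(y),\Gamma_{k-2})$. However, no member of $\cC(U_k(x),\Gamma_k)$ meets both, because $7Q\cap\partial^*A\subset\Gamma_k$. So the second inequality in \eqref{eq:count} is strict for a.e.\ line that intersects both $E$ and $F$ in positive length.

Let $\mu$ be the measure of these lines. Polar coordinates give
\[
\delta^2\ell_k^{2n}\le|E||F|=C\int\int_{E\cap L}\int_{F\cap L}|s-t|^{n-1}\,ds\,dt\,dL\le C\ell_k^{n+1}\mu .
\]
Thus $\Delta(y)\ge\mu\ge c\ell_k^{n-1}$.

Let $b_k$ be the sum of $\ell(Q)^{n-1}$ over the cut cubes of level $k$. Each of these cubes contains $(\ell_k/h)^n$ points of $X$. Hence $V_k-V_{k-2}\ge c_1b_k$, where $c_1=c_1(n)$ does not depend on $\eps$. Summing over $k$ we find
\[
c_1\sum_{k\le M}b_k\le V_M+V_{M-1}\le2\Hm(\Gamma_M)\le2\Hm(\widetilde J)+2\eps\sum_{k\le M}b_k .
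\]
We fix $\eps=\min\{c_0,c_1/4\}$, absorb the last sum, which is finite, and let $M\to\infty$.
\end{proof}

\subsection{The pieces}

The following proposition contains everything that we use later about the partition. It says that, at each location and scale, a piece is attached to one large set that cannot be cut cheaply.

\begin{prop}\label{prop:geo}
There are a partition $(P_j)_{j\ge0}$ of $\R^n$ into sets of positive measure and dyadic cubes $T_j\supset P_j$, $j\ge1$, satisfying \eqref{eq:per}, with the following properties. Put $\ell(T_0)=\infty$, and let $\cG_j$ be the family of dyadic cubes $Q$ that meet $P_j$ and satisfy $\ell(Q)<\ell(T_j)$.
\begin{itemize}
\item[(a)] For every cube $U$ we have $\sum_{j\ge1:\,T_j\subset U}|T_j|\le C|U|$.
\item[(b)] Every dyadic cube belongs to $\cG_j$ for at most $C$ indices $j$.
\end{itemize}
Moreover, for each $Q\in\cG_j$ there is a set $D_j(Q)\subset5Q$ with $|D_j(Q)|\ge\beta|Q|$ such that:
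\begin{itemize}
\item[(c)] If $Q'\in\cG_j$, $Q'\subset3Q$ and $\ell(Q')=\ell(Q)/2$, then $D_j(Q')\subset D_j(Q)$.
\item[(d)] If $A\subset7Q$ and $\Hm(7Q\cap\partial^*A\setminus\widetilde J)\le\eps\ell(Q)^{n-1}$, then
\[
\min\{|D_j(Q)\cap A|,|D_j(Q)\setminus A|\}<\delta|Q| .
\]
\item[(e)] The set $D_j(Q)$ meets no $J$-trap of side at most $\ell(Q)$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: Stopping cubes.} Let $\cS_0$ consist of the dyadic cubes $Q$ for which some cut cube or $\Gamma_\infty$-trap $Q'$ satisfies
\[
\beta\ell(Q)\le\ell(Q')\le\ell(Q),\qquad7Q\cap7Q'\ne\emptyset .
\]
Each $Q'$ gives rise to boundedly many $Q$. By Lemmas \ref{lem:trap} and \ref{lem:cut}, $\sum_{T\in\cS_0}\ell(T)^{n-1}\le C\Hm(J)$.

Call a dyadic cube $Q$ \emph{crowded} if $\sum_{T\in\cS_0,\,T\subsetneq Q}|T|\ge|Q|/2$. Then
\[
\sum_{Q\text{ crowded}}\ell(Q)^{n-1}\le2\sum_{T\in\cS_0}|T|\sum_{Q\supsetneq T}\frac1{\ell(Q)}=2\sum_{T\in\cS_0}\ell(T)^{n-1}.
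\]
Let $\cS$ be the smallest family that contains $\cS_0$ and the children of each of its own crowded members. Then
\begin{equation}\label{eq:pack}
\sum_{T\in\cS}\ell(T)^{n-1}\le C\Hm(J).
\end{equation}
In particular $\sum_{T\in\cS}|T|<\infty$, and a.e.\ point lies in only finitely many cubes of $\cS$. So $\R^n$ is partitioned by the \emph{regions}
\[
P_0=\R^n\setminus\bigcup_{T\in\cS}T,\qquad R(T)=T\setminus\bigcup_{T'\in\cS,\,T'\subsetneq T}T'\quad(T\in\cS).
\]
If $T\in\cS$ is crowded, then $R(T)$ is empty. Otherwise every cube of $\cS$ strictly inside $T$ lies in a cube of $\cS_0$ strictly inside $T$, and hence $|R(T)|\ge|T|/2$.

For a cube $Q$ of level $k$ we abbreviate $\cC(Q)=\cC(7Q,\Gamma_k)$. The pieces $P_j$, $j\ge1$, are those sets $R(T)\cap K$, with $T\in\cS$ and $K\in\cC(T)$, that have positive measure. We put $T_j=T$. All pieces belong to $\mathfrak A(\R^n,\Gamma_\infty\cup\bigcup_{T\in\cS}\partial T)$. Lemmas \ref{lem:comp} and \ref{lem:cut} and \eqref{eq:pack} therefore give $\sum_j\Per(P_j)\le C\Hm(J)$. Note that no cube of $\cG_j$ belongs to $\cS$.

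\emph{Step 2: The components that contain points of $P_j$ are large.} Let $K_k(x)$ be the member of $\cC(Q_k(x))$ containing $x$. For a.e.\ $x$ we have $K_{k+1}(x)\subset K_k(x)$ for all $k$. We claim that
\begin{equation}\label{eq:thick}
|K_k(x)\cap5Q_k(x)|\ge\beta\ell_k^n\qquad\text{for a.e.\ $x\in P_j$ and all $k$ with }\ell_k<\ell(T_j).
\end{equation}
Let $Q$ have level $k$. By Lemma \ref{lem:comp}(ii) and Fubini's theorem, a.e.\ point $z\in3Q$ that is $\ell_k$-free for $\Gamma_\infty$ lies in a member of $\cC(Q)$ that contains a quarter of $B_{\ell_k}(z)\subset5Q$. By Lemma \ref{lem:trap}, this proves \eqref{eq:thick} for all large $k$, depending on $x$.

We continue by downward induction. Suppose \eqref{eq:thick} holds for $k+1$, and $\ell_k<\ell(T_j)$. By \eqref{eq:cubes}, $|K_k(x)\cap3Q_k(x)|\ge8\delta\ell_k^n$. The cube $Q_k(x)$ is not in $\cS$, so it is not a $\Gamma_\infty$-trap. Hence $K_k(x)\cap3Q_k(x)$ contains a set of $\ell_k$-free points of positive measure, and \eqref{eq:thick} holds for $k$.

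By \eqref{eq:thick}, a component $K\in\cC(T)$ that defines a piece has measure at least $8\delta|T|$. So every region contains at most $C$ pieces. With \eqref{eq:pack} this completes the proof of \eqref{eq:per}. It also gives (a), since the regions are disjoint and $|T_j|\le2|R(T_j)|$. Finally it gives (b): if $Q\in\cG_j$ and $j\ge1$, then $T_j$ is the smallest cube of $\cS$ containing $Q$.

\emph{Step 3: Nearby points of $P_j$ lie in the same component.} Let $Q\in\cG_j$ or $Q=T_j$. We claim that $P_j\cap3Q$ lies in a single member $K^j(Q)$ of $\cC(Q)$. For $Q=T_j$ this holds by definition.

Let $Q\in\cG_j$ have level $k$, and let $K\in\cC(Q)$ meet $P_j\cap3Q$. By \eqref{eq:cubes} and Lemma \ref{lem:comp}(i), $K\supset K_{k+1}(x)$ for a.e.\ $x\in K\cap P_j\cap3Q$. Hence \eqref{eq:thick} gives $|K\cap5Q|\ge8\delta|Q|$.

Suppose that there are two such components $K\ne K'$. If $k\le k_0$, this contradicts \eqref{eq:iso} and the choice of $k_0$. If $k>k_0$, we may assume by induction that the claim holds for $\widehat Q$. Then $K$ and $K'$ both lie in $K^j(\widehat Q)$. Since $Q\notin\cS_0$, we have $\Gamma_k\cap7Q=\Gamma_{k-1}\cap7Q$. So \eqref{eq:cut} holds for the component $K^j(\widehat Q)$ and the set $A=K$. This makes $Q$ a cut cube, contrary to $Q\notin\cS_0$.

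\emph{Step 4: Conclusion.} Put $D_j(Q)=K^j(Q)\cap5Q$. By \eqref{eq:thick}, $|D_j(Q)|\ge\beta|Q|$.

In the situation of (c), $K^j(Q')$ lies in a member of $\cC(Q)$. This member meets $P_j\cap3Q$ and therefore equals $K^j(Q)$. Now (c) follows from \eqref{eq:cubes}. Property (d) holds because $D_j(Q)\subset K^j(\widehat Q)\cap5Q$ and $Q$ is not a cut cube.

For (e), suppose that a $J$-trap $Q'$ of side at most $\ell(Q)$ meets $D_j(Q)$. Since $\partial Q'\subset\widetilde J$, the cube $Q'$ contains the whole component $K^j(Q)$. On the other hand $Q'$ is a $\Gamma_\infty$-trap and $Q\notin\cS_0$, so $\ell(Q')<\beta\ell(Q)$. This contradicts $|K^j(Q)|\ge\beta|Q|$.
\end{proof}

\section{Removing the jumps: Proof of Theorem \ref{thm:main}}\label{sec:ext}

We treat both parts of the theorem with the same notation.
\begin{itemize}
\item In case (i), let $\A=\nabla$ and $q=1$, and let $\mathcal N$ be the space of constants.
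\item In case (ii), let $\A=e$ and $q=(1+p)/2$, and let $\mathcal N$ be the space of rigid motions.
\end{itemize}
In both cases we put
\[
g=|\A u|,\qquad m(Q)=\Big(\fint_{11Q}g^q\,dx\Big)^{1/q},\qquad\mathcal Mg(x)=\sup_{U\ni x}\Big(\fint_Ug^q\,dy\Big)^{1/q},
\]
where $U$ ranges over cubes with sides parallel to the axes. Since $q<p$, we have $\|\mathcal Mg\|_p\le C\|g\|_p$.

\subsection{A local estimate}

\begin{lemma}\label{lem:local}
For every $j$ and every $Q\in\cG_j$ there is $a\in\mathcal N$ with
\[
|\{x\in D_j(Q):|u(x)-a(x)|>C\ell(Q)m(Q)\}|\le2\delta|Q| .
\]
\end{lemma}

\begin{proof}[Proof in case (i)]
Write $D=D_j(Q)$ and put
\[
t^-=\inf\{t:|D\cap\{u\le t\}|\ge\delta|Q|\},\qquad t^+=\sup\{t:|D\cap\{u>t\}|\ge\delta|Q|\}.
\]
Then $t^-\le t^+$, and $t^-\le u\le t^+$ on $D$ outside a set of measure at most $2\delta|Q|$. Apply Proposition \ref{prop:geo}(d) to $A=7Q\cap\{u>t\}$ for $t^-<t<t^+$. The coarea formula for the truncations of $u$ gives
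\[
(t^+-t^-)\,\eps\,\ell(Q)^{n-1}\le\int_\R\Hm(7Q\cap\partial^*\{u>t\}\setminus J)\,dt\le\int_{7Q}|\nabla u|\,dx .
\]
We take $a=t^-$.
\end{proof}

\subsection{The local estimate for the symmetrized gradient}

In this subsection $u$ is as in Theorem \ref{thm:main}(ii). No coarea formula is available, so we construct the sets $A$ for Proposition \ref{prop:geo}(d) directly. We need two preliminary lemmas.

\begin{lemma}\label{lem:cont}
At $\Hm$-a.e.\ $z\notin J$ the function $u$ has an approximate limit $\tilde u(z)\in\R^n$.
\end{lemma}

\begin{proof}
By the density theorem \cite[Theorem 2.56]{AFP}, for $\Hm$-a.e.\ $z\notin J$ we have
\[
\Hm(J\cap B_r(z))+\int_{B_r(z)}g^p\,dx=o(r^{n-1}).
\]
Apply \eqref{eq:CCS}, rescaled to $B_r(z)$, and then the classical Korn--Poincar\'e inequality. We obtain rigid motions $a_r$ and sets $\omega_r$ with
\[
|\omega_r|=o(r^n),\qquad\int_{B_r(z)\setminus\omega_r}|u-a_r|^p\,dx=o(r^{n+p-1}).
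\]
Markov's inequality and \eqref{eq:poly} give $\sup_{B_r(z)}|a_r-a_{r/2}|\le Cr^{1-1/p}$ for small $r$. Hence, along $r=2^{-k}\to0$, the values $a_r(z)$ converge and $r|\nabla a_r|\to0$. Their limit is the approximate limit of $u$ at $z$.
\end{proof}

We recall the slicing theorems \cite[Theorems 8.1 and 9.1]{DM}. On a.e.\ line with direction $\theta$, the function $u\cdot\theta$ is in $\SBV_\loc$, jumps only in $J$, and has derivative $e(u)\theta\cdot\theta$. Consequently, for a.e.\ pair $(x,y)$ with $[x,y]\cap J=\emptyset$,
\begin{equation}\label{eq:segment}
|(u(x)-u(y))\cdot(x-y)|\le|x-y|\int_{[x,y]}g\,d\mathcal H^1 .
\end{equation}
We write $\eta(Q)=\ell(Q)\fint_{5Q}g\,dx$.

\begin{lemma}\label{lem:list}
If $Q$ is not a $J$-trap, there is a nonempty set $\cR(Q)$ of at most $C$ rigid motions such that:
\begin{itemize}
\item[(i)] We have $\min_{a\in\cR(Q)}|u-a|\le C\eta(Q)$ on $3Q$, outside a set of measure at most $2\delta|Q|$.
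\item[(ii)] Each $a\in\cR(Q)$ satisfies $|u-a|\le C\eta(Q)$ on a subset of $5Q$ of measure at least $\beta|Q|$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling we may assume $\ell(Q)=1$. Write $\eta=\eta(Q)$. Let $E\subset3Q$ be any set of points that are $1$-free for $J$, with $|E|\ge\delta$. We will find a rigid motion $a$ and sets $E_1\subset E$ and $Y\subset5Q$ with
\[
|E_1|\ge c,\qquad|Y|\ge\beta,\qquad|u-a|\le C\eta\ \text{ on }E_1\cup Y .
\]
This suffices. Indeed, we start with the set of all $1$-free points of $3Q$ and remove $E_1$ repeatedly, until less than measure $\delta$ remains.

For $t>0$ and $x\in E$ let
\[
G_x=\{y\in B_1(x):|(u(x)-u(y))\cdot(x-y)|\le t\eta\}\subset5Q .
\]
We have $\int_{5Q}\int_{5Q}\int_{[x,y]}g\,d\mathcal H^1\,dx\,dy\le C\eta$. By \eqref{eq:segment} and Markov's inequality, we can thus fix $t=t(n)$ so that $E_0=\{x\in E:|G_x|\ge|B_1|/8\}$ has measure at least $\delta/2$.

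The set of tuples $(x,y_0,\dots,y_n)$ with $x\in E_0$ and all $y_i\in G_x$ has measure at least $c$. This remains true after we discard those with $|\det(y_1-y_0,\dots,y_n-y_0)|<c'$, for a small $c'=c'(n)$. By Fubini's theorem there are points $y_0,\dots,y_n$ whose determinant has modulus at least $c'$, and a set $E_1\subset E_0$ with $|E_1|\ge c$, such that $y_i\in G_x$ for all $i$ and all $x\in E_1$. Subtracting the expressions for $y_i$ and $y_0$ we get, for $x\in E_1$,
\[
\big|u(x)\cdot(y_0-y_i)-u(y_i)\cdot(x-y_i)+u(y_0)\cdot(x-y_0)\big|\le2t\eta,\qquad i=1,\dots,n .
\]
Hence there is an affine map $b$ with $|u-b|\le C\eta$ on $E_1$.

Next let
\[
Y=\Big\{y\in5Q:|\{x\in E_1:y\in G_x\}|\ge\frac{|B_1||E_1|}{16\cdot5^n}\Big\}.
\]
Since $\int_{E_1}|G_x|\,dx\ge|B_1||E_1|/8$, we have $|Y|\ge|B_1|/16\ge\beta$. For $y\in Y$, the quadratic polynomial
\[
x\mapsto(b(x)-u(y))\cdot(x-y)
\]
is bounded by $C\eta$ on a subset of $5Q$ of measure at least $c$. By \eqref{eq:poly}, it is bounded by $C\eta$ on $5Q$, and so are its derivatives. Its Hessian is $2e(b)$, and its gradient at $x=y$ is $b(y)-u(y)$. Therefore $|u-b|\le C\eta$ on $Y$, and $b$ is within $C\eta$ of a rigid motion $a$ on $5Q$.
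\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local} in case (ii)]
Let $Q$ have level $k$, and write $\ell=\ell(Q)$, $m=m(Q)$ and $D=D_j(Q)$. Let $Z$ be the union of all $J$-traps of side at most $\ell$ that meet $7Q$. Then $Z\in\mathfrak A(\R^n,\widetilde J)$, and $|D\cap Z|=0$ by Proposition \ref{prop:geo}(e).

\emph{Step 1: Outside $Z$, the function $u$ follows finitely many rigid motions.} Let $\cR$ be the union of the sets $\cR(Q')$ over the cubes $Q'\subset7Q$ of level $k$ that are not $J$-traps. Then $\#\cR\le C$. We claim that, for a.e.\ $x\in7Q\setminus Z$,
\begin{equation}\label{eq:follow}
\min_{a\in\cR}|u(x)-a(x)|\le C\sum_{i\ge k}\eta(Q_i(x)).
\end{equation}
We may assume that the sum is finite and that $u$ is approximately continuous at $x$. None of the cubes $Q_i=Q_i(x)$, $i\ge k$, is a $J$-trap.

Let $a'\in\cR(Q_{i+1})$. The set given for $a'$ by Lemma \ref{lem:list}(ii) lies in $3Q_i$ and has measure at least $8\delta|Q_i|$. By Lemma \ref{lem:list}(i), some $a\in\cR(Q_i)$ therefore satisfies $|a-a'|\le C\eta(Q_i)$ on a subset of $3Q_i$ of measure at least $c|Q_i|$. By \eqref{eq:poly},
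\[
|a(x)-a'(x)|\le C\eta(Q_i).
\]
Iterating, we see that at $x$ every element of every $\cR(Q_i)$ differs from some element of $\cR$ by at most the right-hand side of \eqref{eq:follow}. On the other hand, Lemma \ref{lem:list}(ii), approximate continuity and \eqref{eq:poly} imply $\max_{a\in\cR(Q_i)}|a(x)-u(x)|\to0$ as $i\to\infty$. This proves \eqref{eq:follow}.

\emph{Step 2: We remove the set where the sum in \eqref{eq:follow} is large.} Let $t\ge1$. Consider the dyadic cubes $Q'\subset7Q$ of side at most $\ell$ with
\[
\int_{5Q'}g^q\,dx>t^qm^q\,\ell\,\ell(Q')^{n-1}.
\]
By Vitali's lemma there is a subfamily such that the cubes $5Q'$ are disjoint and the cubes $25Q'$ cover the whole family. Let $\omega_1$ be the union of these cubes $25Q'$. The subfamily satisfies $\sum\ell(Q')^{n-1}\le Ct^{-q}\ell^{n-1}$, and it is empty if $m=0$.

For $x\in7Q\setminus\omega_1$ and $i\ge k$ we have $\eta(Q_i(x))\le t\,m\,\ell^{1/q}\ell_i^{1-1/q}$. Since $q>1$, \eqref{eq:follow} yields
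\begin{equation}\label{eq:s0}
\min_{a\in\cR}|u-a|\le s_0:=Ct\ell m\qquad\text{a.e.\ in }7Q\setminus(Z\cup\omega_1).
\end{equation}

\emph{Step 3: We group the rigid motions.} Let $\Lambda\ge4$, and let $\|\cdot\|$ be the supremum norm on $7Q$. By the pigeonhole principle there is $s=\Lambda^is_0$ with $0\le i\le(\#\cR)^2$ such that no distance $\|a-b\|$, $a,b\in\cR$, lies in $(s,\Lambda s]$. Then $\|a-b\|\le s$ defines an equivalence relation on $\cR$.

Let $a,b\in\cR$ be inequivalent, and suppose that the set $S_{ab}=\{x\in7Q:|a(x)-b(x)|\le2s\}$ is nonempty. Since $\|a-b\|>\Lambda s\ge4s$, the skew-symmetric matrix $W=\nabla(a-b)$ has operator norm $|W|\ge c\|a-b\|/\ell$. There is a two-dimensional subspace on which $W$ acts as $|W|$ times a rotation, and $W$ preserves its orthogonal complement. For $x,x'\in S_{ab}$ we have $|W(x-x')|\le4s$. So the projection of $S_{ab}$ to this subspace has diameter at most $C\ell/\Lambda$. Hence $S_{ab}$ is covered by $C\Lambda^{n-2}$ open cubes of side $\ell/\Lambda$.

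Let $\omega$ be the union of $\omega_1$ and all these cubes, over all inequivalent pairs. It is a union of open cubes, and the $(n-1)$-th powers of their sides sum to at most $C(t^{-q}+\Lambda^{-1})\ell^{n-1}$. We fix $t$ and $\Lambda$, depending only on $n$ and $p$, so that
\begin{equation}\label{eq:omega}
\Hm(\partial^*\omega)\le\eps\ell^{n-1},\qquad|\omega|\le\delta\ell^n .
\end{equation}
Then $s\le C\ell m$.

\emph{Step 4: The groups are separated by cheap cuts.} For an equivalence class $\alpha$ let
\[
A_\alpha=\{x\in7Q\setminus(Z\cup\omega):|u(x)-a(x)|\le s_0\text{ for some }a\in\alpha\}.
\]
By \eqref{eq:s0} and $S_{ab}\subset\omega$, these sets partition $7Q\setminus(Z\cup\omega)$. We claim that
\begin{equation}\label{eq:bdry}
7Q\cap\partial^*A_\alpha\subset\widetilde J\cup\partial^*\omega\qquad\text{up to an $\Hm$-null set.}
\end{equation}
If not, Lemma \ref{lem:cont} gives a point $z\in7Q\cap\partial^*A_\alpha$ outside $\partial^*(Z\cup\omega)$ at which $\tilde u(z)$ exists. Since $A_\alpha$ has positive upper density at $z$, the set $Z\cup\omega$ has density zero there. Hence another set $A_{\alpha'}$ also has positive upper density at $z$. It follows that $\tilde u(z)$ is within $s_0$ of both $a(z)$ and $b(z)$, for some $a\in\alpha$ and $b\in\alpha'$. Then $z\in S_{ab}$ is an interior point of $\omega$, a contradiction.

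By \eqref{eq:omega} and \eqref{eq:bdry}, Proposition \ref{prop:geo}(d) applies to every union $A$ of sets $A_\alpha$. Also $\sum_\alpha|D\cap A_\alpha|\ge(\beta-\delta)\ell^n\ge3\delta\ell^n$. If every term were smaller than $\delta\ell^n$, some union $A$ would satisfy $\delta\ell^n\le|D\cap A|<2\delta\ell^n$, contradicting (d). So $|D\cap A_\alpha|\ge\delta\ell^n$ for some $\alpha$, and (d) gives $|D\setminus A_\alpha|<\delta\ell^n$. Any $a\in\alpha$ satisfies $|u-a|\le2s\le C\ell m$ on $A_\alpha$.
\end{proof}

\subsection{The extension}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the partition of Proposition \ref{prop:geo}. In the first two steps $j$ is fixed.

\emph{Step 1: The local approximations are compatible.} For $Q\in\cG_j$ let $a_Q\in\mathcal N$ be given by Lemma \ref{lem:local}. If $j\ge1$, fix a child $Q^0\in\cG_j$ of $T_j$. Put $a_j=a_{Q^0}$, and put $a_Q=a_j$ for all dyadic $Q\supset T_j$. Now $a_Q$ is defined for every dyadic cube that meets $P_j$. We claim that any two such cubes satisfy
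\begin{equation}\label{eq:link}
\sup_{5Q}|a_Q-a_{Q'}|\le C\ell(Q)m(Q)\qquad\text{if }Q'\subset3Q\text{ and }\ell(Q')=\ell(Q)/2 .
\end{equation}
If $Q\in\cG_j$, then $D_j(Q')\subset D_j(Q)$ and $|D_j(Q')|\ge8\delta|Q|$. So both approximations from Lemma \ref{lem:local} hold on a set of measure at least $4\delta|Q|$, and \eqref{eq:poly} gives \eqref{eq:link}. If $Q=T_j$, choose a child of $Q'$ that meets $P_j$. It lies in $3Q'\cap3Q^0$, and we apply the previous case twice. If $Q\supsetneq T_j$, the left-hand side vanishes.

\emph{Step 2: Whitney approximations.} Fix $N\in\Z$. Call a dyadic cube $Q$ \emph{near} if $3Q$ meets $P_j$. The parent of a near cube is near, and every point lies in some near cube. Let $\cW_j^N$ consist of the cubes of level at most $N$ that have a near parent and that are either not near or of level $N$. These cubes tile $\R^n$.

The levels of touching cubes $Q,Q'\in\cW_j^N$ differ by at most one. Indeed, if $\ell(Q')\le\ell(Q)/4$, then $3\widehat{Q'}\subset3Q$, so $Q$ would be near and of level less than $N$.

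For $Q\in\cW_j^N$ choose a dyadic cube $Q^*\subset3\widehat Q$ of side $2\ell(Q)$ that meets $P_j$. Let $(\varphi_Q)$ be a smooth partition of unity with $\varphi_Q\geq0$ supported in $\frac98Q$ and $|\nabla\varphi_Q|\le C/\ell(Q)$. Define
\[
w_j^N=\sum_{Q\in\cW_j^N}\varphi_Q\,a_{Q^*}.
\]

Let $Q,Q'\in\cW_j^N$ touch. Within a bounded number of generations, $Q^*$ and $Q'^*$ have ancestors of equal size that touch or coincide. One of them has a child that meets $P_j$, and this child lies in the triples of both. Applying \eqref{eq:link} a bounded number of times, we find $\lambda=\lambda(n)$ such that
\[
\sup_Q|a_{Q^*}-a_{Q'^*}|\le C\ell(Q)\,m^*(Q),\qquad m^*(Q):=\Big(\fint_{\lambda Q}g^q\,dx\Big)^{1/q}.
\]
On $Q$ we have $w_j^N=a_{Q^*}+\sum_{Q'}\varphi_{Q'}(a_{Q'^*}-a_{Q^*})$, where the sum runs over the cubes touching $Q$. Since $\A$ vanishes on $\mathcal N$, it follows that
\begin{equation}\label{eq:grad}
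|\A w_j^N|\le Cm^*(Q)\le C\mathcal Mg\qquad\text{on }Q\in\cW_j^N .
\end{equation}
If $j\ge1$ and $\ell(Q)\ge\ell(T_j)$, then $w_j^N=a_j$ on $Q$. All other cubes of $\cW_j^N$ lie in $3T_j$. Thus $w_j^N=a_j$ outside $3T_j$.

We next show that $w_j^N\to u$ a.e.\ in $P_j$. Let $x$ be a density point of $P_j$ at which $u$ is approximately continuous and $\mathcal Mg(x)<\infty$. For large $N$, the value $w_j^N(x)$ is a convex combination of values $a_Q(x)$, where $Q\in\cG_j$ has side comparable to $\ell_N$ and distance at most $C\ell_N$ from $x$. By Lemma \ref{lem:local}, $|u-a_Q|\le C\ell_N\mathcal Mg(x)$ on a subset of $5Q$ of measure at least $\beta|Q|/2$. Approximate continuity and \eqref{eq:poly} now give $w_j^N(x)\to u(x)$.

\emph{Step 3: Summation over the pieces.} Let $\mathcal V_j$ be the family of cubes $Q\in\cW_j^N$ with $\ell(Q)<\ell(T_j)$. We claim that for every dyadic cube $R$,
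\begin{equation}\label{eq:carleson}
\sum_j\ \sum_{Q\in\mathcal V_j,\,Q\subset R}|Q|\le C|R| .
\end{equation}
The inner sum is at most $|R|$, and for $j\ge1$ it is at most $|3T_j|$. If it is not empty, then $P_j$ meets $3\widehat R$. We distinguish two kinds of such indices. If $\ell(T_j)>\ell(\widehat R)$, then one of the $3^n$ cubes of side $\ell(\widehat R)$ in $3\widehat R$ belongs to $\cG_j$. By Proposition \ref{prop:geo}(b), there are at most $C$ such $j$. If $\ell(T_j)\le\ell(\widehat R)$, then $T_j\subset3\widehat R$, and we use Proposition \ref{prop:geo}(a). This proves \eqref{eq:carleson}.

Let $p<\infty$ and $t>0$. The dyadic cubes with $m^*(Q)>t$ lie in the set $\{\mathcal Mg>t\}$, which has finite measure. Applying \eqref{eq:carleson} to the maximal ones gives
\[
\sum_j\ \sum_{Q\in\mathcal V_j,\,m^*(Q)>t}|Q|\le C|\{\mathcal Mg>t\}| .
\]
We integrate against $pt^{p-1}\,dt$ and use \eqref{eq:grad}. Uniformly in $N$, we obtain
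\begin{equation}\label{eq:sum}
\sum_j\int_{\R^n}|\A w_j^N|^p\,dx\le C\sum_j\sum_{Q\in\mathcal V_j}|Q|\,m^*(Q)^p\le C\int_{\R^n}(\mathcal Mg)^p\,dx\le C\int_{\R^n}g^p\,dx .
\end{equation}

\emph{Step 4: Passage to the limit.} Let $U$ be a cube that meets $P_j$. By the inequalities of Poincar\'e and Korn, there are $c^N\in\mathcal N$ such that $w_j^N-c^N$ is bounded in $W^{1,p}(U)$ as $N\to\infty$. Since $w_j^N$ converges a.e.\ on $U\cap P_j$, Markov's inequality and \eqref{eq:poly} show that $c^N$ is bounded.

Along a diagonal subsequence we thus have $w_j^N\rightharpoonup w_j$ in $W^{1,p}_\loc$ for every $j$. The limits satisfy $w_j=u$ a.e.\ in $P_j$, and $w_j=a_j$ outside $3T_j$ for $j\ge1$. By lower semicontinuity they also satisfy the bound \eqref{eq:sum}. This proves (i) for $p<\infty$. For $p=\infty$ we use \eqref{eq:grad} in place of \eqref{eq:sum}.

In case (ii) it remains to apply Korn's inequality. For $j\ge1$ we apply it to the compactly supported field $w_j-a_j$. For $j=0$ we apply it on balls, where its constant does not depend on the radius, and let the radius tend to infinity. This gives $a_0$ and completes the proof.
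\end{proof}

\begin{rem}
In the piecewise Poincar\'e inequality of \cite{Fr}, the area of the interfaces outside the jump set can be made arbitrarily small. This is impossible in Theorem \ref{thm:main}. Let $J$ be a flat disc and let $u$ jump at every point of $J$. Sobolev functions do not jump, so $\Hm$-almost all of $J$ consists of interfaces. Almost every line that crosses $J$ orthogonally begins and ends in $P_0$, so it must cross a second interface. Hence $\Hm(\bigcup_j\partial^*P_j\setminus J)\ge\Hm(J)$.
\end{rem}

\section{Application to bounded domains and anisotropic energies}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Constants may now depend on $p$ and $\Omega$. We first find a set $\omega\subset\Omega$ with $\Per(\omega)\le C\Hm(J_u)$, and a function $w_0\in W^{1,p}(\Omega)$ with $w_0=u$ in $\Omega\setminus\omega$ and $\|\A w_0\|_p\le C\|\A u\|_p$.

If $\Hm(J_u)$ exceeds a small constant, take $\omega=\Omega$ and $w_0=0$. Otherwise, in the case of $\GSBD^p$, use \eqref{eq:CCS}. In the scalar case we follow \cite[Section 2.1]{GG} and apply \eqref{eq:CCS} to $(u,0,\dots,0)$. We obtain $\omega$ and $w$, with $|\omega|\le|\Omega|/2$. Korn's inequality gives a skew-symmetric matrix $W$ with $\|\nabla w-W\|_p\le C\|\nabla u\|_p$. The last $n-1$ rows of $\nabla w$ vanish a.e.\ in $\Omega\setminus\omega$, and $W$ is determined by its last $n-1$ rows. So $|W|\le C\|\nabla u\|_p$, and we let $w_0$ be the first component of $w$.

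By slicing, the function $u\chi_\omega$, extended by zero, lies in $\GSBV^p(\R^n)$ or $\GSBD^p(\R^n)$, respectively, and jumps only in $J=J_u\cup\partial^*\omega$. We apply Theorem \ref{thm:main} to it and intersect the resulting pieces with $\omega$. Together with $P_0=\Omega\setminus\omega$, they form the required partition. The perimeter bound follows from \eqref{eq:per} and Lemma \ref{lem:comp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aniso}]
Apply the slicing theory of \cite[Section 3.11]{AFP} to the truncations of $u$. For a.e.\ $t\in I$, the function $u_t=u(t,\cdot)$ lies in $\GSBV^p(S)$, has gradient $\nabla'u(t,\cdot)$, and satisfies $\Hm(J_{u_t}\setminus(J_u)_t)=0$. Put
\[
f(t)=\int_S|\nabla'u(t,x')|^p\,dx',\qquad h(t)=\Hm((J_u)_t).
\]
The coarea formula on the rectifiable set $J_u$ gives $\int_Ih\,dt=\int_{J_u}|\nu'|\,d\mathcal H^{m+n-1}$.

Apply Theorem \ref{thm:domain} to $u_t$. We number the pieces so that $P_0^t$ is a largest one, and add empty pieces if necessary. By the relative isoperimetric inequality, $|P_j^t|\le C\Per(P_j^t;S)$ for $j\ge1$. So for a.e.\ $t$ there are a partition $(P_j^t)$ of $S$ and $w_j^t\in W^{1,p}(S)$ with $u_t=w_j^t$ a.e.\ in $P_j^t$ and
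\[
\sum_j\int_S|\nabla w_j^t|^p\,dx'\le Cf(t),\qquad|S\setminus P_0^t|+\sum_j\Per(P_j^t;S)\le Ch(t).
\]

As stressed in \cite{GG}, these choices must be made measurably in $t$. After removing a null set from $I$, the maps $f$, $h$ and $t\mapsto u_t$ are Borel, the last one for convergence in measure. The conditions above then define a Borel set of points $(t,(\chi_{P_j^t},w_j^t)_j)$ in the Polish space $I\times(L^1(S)\times W^{1,p}(S))^{\mathbb N}$. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke} states that such a set has a universally measurable selection over its projection to $I$. We take jointly measurable representatives of the selected functions and integrate in $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geo}]
Let $z$ range over a countable dense subset of $\R^n\setminus J$, and let $R\in\mathbb N$. The function $u_{z,R}=\min\{d(z,\cdot),R\}$ is bounded and locally $1$-Lipschitz in $\R^n\setminus J$. By \cite[Proposition 4.4]{AFP}, it lies in $\SBV_\loc(\R^n)$ and jumps only in $J$.

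Apply Theorem \ref{thm:main}(i) with $p=\infty$. Outside a single null set containing $J$, we have
\[
|u_{z,R}(x)-u_{z,R}(y)|\le C(n)|x-y|
\]
for all $z$ and $R$, and all $x,y$ in the same piece. We conclude by letting $z\to x$ and then $R\to\infty$.
\end{proof}

\end{document}
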